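\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\XX}{{\mathbb X}}
\newcommand{\LL}{{\mathsf L}}
\newcommand{\bu}{{\mathbf u}}
\newcommand{\bX}{{\mathbf X}}
\newcommand{\bxi}{{\boldsymbol\xi}}
\newcommand{\la}{\lessapprox}

\title[The hyperbolic $\Phi^4_3$ model on manifolds]
{Invariant Gibbs measures and a global flow for the cubic wave equation on closed three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
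\begin{document}

\begin{abstract}
We consider the renormalized defocusing cubic wave equation on an arbitrary closed Riemannian manifold of dimension three. We construct a global flow which preserves the $\Phi^4_3$ Gibbs measure, and we prove that its trajectories are the only solutions in a natural class. As a consequence almost every solution is recurrent. Such a flow was previously known only on the flat torus.
\end{abstract}
\maketitle

\section{Introduction}
This paper is concerned with the hyperbolic $\Phi^4_3$ model, that is, the equation
\begin{equation}\label{nlw}
\partial_t^2u+(1-\Delta)u+u^3-\infty\cdot u=0
\end{equation}
in three space dimensions, with data distributed according to the Gibbs measure. Such data have regularity below $-1/2$, and the nonlinearity needs two renormalizations. Invariant Gibbs measures for dispersive equations have been much studied since \cite{LRS,B}. For wave equations the theory covers compact surfaces \cite{OT,ORT} and radial solutions in a three dimensional ball \cite{BT,BB}. On the flat torus ${\mathbb T}^3$, after work on quadratic and Hartree nonlinearities \cite{GKO,OOT,Br}, the problem for \eqref{nlw} was solved by Bringmann, Deng, Nahmod and Yue \cite{BDNY}. Their proof rests on Fourier series and lattice point counting. On curved three-manifolds, a $\Phi^4_3$ measure and its parabolic dynamics were constructed by Bailleul, Dang, Ferdinand and T\^o \cite{BDFT} (see also \cite{Ba}), but to our knowledge the Hamiltonian dynamics has remained open. We construct it here, with no assumption on the geometry.

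Let $\M$ be a smooth closed connected Riemannian manifold of dimension three, and let $D=(1-\Delta)^{1/2}$. Fix a smooth nonincreasing $\rho$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, with $\sqrt{-\rho'}$ smooth. Set $P_N=\rho(D/N)$, $P_\infty=1$ and $u_N=P_Nu$. Given a dyadic truncation level $L\le\infty$, define
$$C_N(t)=P_NP_LD^{-2}\cos tD,\qquad R_N(t)=-\partial_tC_N(t).$$
We identify operators with their kernels, and \emph{products of kernels are pointwise}. The renormalized powers are
$$W_N(u)=u_N^2-\sigma_N,\qquad F_N(u)=u_N^3-3\sigma_Nu_N+b_Nu_N,$$
where
$$\sigma_N(x)=(P_N^2P_LD^{-2})(x,x),\qquad b_N(x)=m(x)+6\int C_N(0,x,y)^3dy .$$
Here $m$ is any smooth real function, which allows for finite renormalizations. Note that $F_N$ does not depend on $L$ when $L\ge 2N$.

For $L<\infty$ the truncated equation, posed on the range of $P_L$, is
\begin{equation}\label{trunc}
\partial_tu=\pi,\qquad \partial_t\pi=-D^2u-P_LF_{2L}(u).
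\end{equation}
Let $V(u)=\int\frac14u^4+\frac12(b_{2L}-3\sigma_{2L})u^2$. Let $\nu_L$ be the probability measure with density proportional to $e^{-V}$ with respect to the gaussian measure of covariance $P_LD^{-2}$. Let $\mu_L$ be the product of $\nu_L$ with the gaussian measure of covariance $P_L$. By conservation of energy and Liouville's theorem, \eqref{trunc} has a global flow which preserves $\mu_L$.

\begin{thm}\label{tight}
The family $(\nu_L)$ is tight in $H^s(\M)$ for every $s<-1/2$.
\end{thm}

From now on $\nu_\infty$ is the weak limit of any convergent sequence $\nu_{L_j}$ with $L_j\to\infty$. The Gibbs measure $\mu=\mu_\infty$ is the product of $\nu_\infty$ with white noise.

\begin{defn}\label{def}
A \emph{Gibbs solution} at level $L\le\infty$ is a random process $\bu=(u,\pi)$, $\pi=\partial_tu$, continuous from $\R$ into some negative Sobolev space, with the following two properties. First, $\bu(t)$ has law $\mu_L$ for every $t$. Second, there are $\delta,k,\Theta>0$ such that
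\begin{equation}\label{rate}
\E\|e_N(s,t)\|_{H^{-k}}\le\Theta N^{-\delta}\qquad\text{for all dyadic $N$ and }|t-s|\le1,
\end{equation}
where $e_N(s,t)=\pi(t)-\pi(s)+\int_s^t(D^2u+P_LF_N(u))dr$.
\end{defn}

For $L=\infty$, condition \eqref{rate} says that $u$ solves \eqref{nlw}, the nonlinearity converging at some polynomial rate. No expansion of $u$ is assumed. Our main result is the following.

\begin{thm}\label{main}
There is a measurable map $\bu_0\mapsto(\Phi_t\bu_0)_{t\in\R}$, defined $\mu$ almost everywhere, with the following properties.
\begin{enumerate}
\item If $\bu_0$ has law $\mu$, then $\Phi_t\bu_0$ is a Gibbs solution at level $\infty$. In particular $\Phi_t$ preserves $\mu$. For all $s,t$ we have $\Phi_{t+s}=\Phi_t\circ\Phi_s$ almost everywhere.
\item Every Gibbs solution at level $\infty$, on any probability space, almost surely satisfies $\bu(t)=\Phi_t\bu(0)$ for all $t$.
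\item The solutions of \eqref{trunc} with initial laws $\mu_{L_j}$ converge in law to $\Phi_t\bu_0$ in $C(\R;H^{-5}\times H^{-5})$.
\end{enumerate}
\end{thm}

We now describe the proof. We do not build a local theory around a perturbative expansion. Instead, we write the time integral of an observable along the solution as its integral along the free wave, plus the time integral of a polynomial in $\bu(s)$. Since the law of $\bu(s)$ is known, that polynomial has to be estimated only at one time, and only on average. Tzvetkov and Visciglia \cite{TV} used a fixed time $L^q$ estimate of this kind to control almost conserved energies of the Benjamin-Ono equation. Here it is combined with a comparison principle (Proposition~\ref{static}), which bounds any Banach valued polynomial under $\mu_L$ by decoupled gaussian chaoses. The outcome is a set of bounds valid for every Gibbs solution. They reduce uniqueness to a linear problem, in which only diagrams with two vertices appear. The geometry enters through Hadamard's formula for the wave kernel.

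Several ingredients come from earlier work. Lemma~\ref{var} adapts to manifolds the variational method of Barashkov and Gubinelli \cite{BG}. The use of a decomposition of the data into a gaussian field, a cubic chaos and a smoother remainder is central in \cite{BDNY}, as are the random tensor estimates of \cite{DNY}. The identity $R_N=-\partial_tC_N$ plays the role of the sine cancellation of \cite{GKO,Br,BDNY}. Definition~\ref{def} is in the spirit of the energy solutions of \cite{GP}.

Poincar\'e's recurrence theorem, applied to $\Phi_1$, gives the following consequence.

\begin{cor}
Let $s<-1/2$. For $\mu$ almost every $\bu_0$ there are times $t_n\to\infty$ such that $\Phi_{t_n}\bu_0\to\bu_0$ in $H^s\times H^{s-1}$.
\end{cor}

Theorem~\ref{main} applies to every limit point of $(\nu_L)$. We do not prove that the limit point is unique, nor do we identify it with the measure of \cite{BDFT}. On the torus, \cite{BDNY} proves almost sure convergence of truncated solutions issued from a common datum, whereas our convergence statement is in law.

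\begin{notation}
The letters $K,M,N,Q$ denote dyadic integers, and real powers of them are rounded. We write $[A]_M=A_{2M}-A_M$; for instance $[RC]_M=R_{2M}C_{2M}-R_MC_M$. We write $A\la B$ if $A\le C_\varepsilon N_*^\varepsilon B$ for all $\varepsilon>0$, where $N_*$ is the largest frequency parameter involved. Constants do not depend on $L$. The symbol $\|\cdot\|_p$ is the norm in $L^p$ of the probability space, for an arbitrary $p<\infty$. We set $d=d(x,y)$ and $\Pi_K=1_{D\le K}$, and $S(t)(u,\pi)=\cos(tD)u+D^{-1}\sin(tD)\pi$.

We use freely the bound $\Pi_K(x,x)\lesssim K^3$, the usual Sobolev and Besov product estimates, gaussian hypercontractivity, and the following three facts. A product of functions of frequency at most $K$ has rapidly decaying components at frequencies above $K^{1+\varepsilon}$; we call these negligible. A pointwise bound in all $\|\cdot\|_p$ holds for the supremum, in the sense of $\la$, if the derivatives are polynomially bounded. The pointwise product of positive semidefinite kernels is monotone in each factor.
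\end{notation}

\section{On the kernel of the wave group}
This section contains all the geometric information that we need. Let $E_\lambda(t)=a(D/\lambda)e^{\pm itD}$, with $a$ in a bounded subset of $C_c^\infty(0,\infty)$. We fix $T_0\le 1$, small compared with the injectivity radius.

\begin{prop}\label{kernels}
For $|t|\le T_0$ and $j=0,1,2$ we have
\begin{gather}
|C_N|\la(N^{-1}+|t|+d)^{-1},\qquad \int\frac{|E_\lambda|\,dy}{(|t|+d)^{j}}\lesssim\lambda^j(1+\lambda|t|)^{1-j},\label{k1}\\
\int|R_N(t,x,y)|\,(1/N'+d(y,y'))^{-j}dy\la|t|^{1-j}.\label{k2}
\end{gather}
On a time interval of length $T_0$, the space-time kernel $(E_\lambda E_{\lambda'})(t-s,x,y)$ satisfies
\begin{equation}\label{k3}
\|E_\lambda E_{\lambda'}\|_{L^2H^{-1/2}\to L^2H^{1/2}}\la\lambda\lambda'\min(\lambda,\lambda').
\end{equation}
The kernel $\CC=6[C^3]_M$ satisfies $18[RC^2]_M=-\partial_t\CC$ and
\begin{equation}\label{k4}
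\|\CC(t)\|_{L^2\to L^2}\la(1+M|t|)^{-1},\qquad \|\CC(0)-[b]_M\|_{H^1\to L^2}\la M^{-1}.
\end{equation}
Finally $\|C_N(0)^2\|_{H^{-1/2}\to H^{1/2}}\la1$, and for every $s$
\begin{equation}\label{k5}
\|R_NC_N(t)\|_{H^s\to H^s}\la1,\qquad \|[RC]_M(t)\|_{H^1\to H^{3/4}}\la(M|t|)^{-1/12}.
\end{equation}
\end{prop}

\begin{lem}\label{param}
Up to an error $O(\lambda^{-\infty})$ in $C^\infty$, we have $E_\lambda(t,x,y)=k(t,d;x,y)$, where $k(t,r;\cdot,\cdot)$ vanishes for $r\ge4T_0$ and, for all $n$,
$$\|k(t,r)\|_{C^n}+|t|\,\|(\partial_{|t|}+\partial_r)k(t,r)\|_{C^n}\lesssim\lambda^3(1+\lambda|t|)^{-1}(1+\lambda||t|-r|)^{-n}.$$
Moreover, any kernel $k(d;x,y)$ supported in $r\le4T_0$ satisfies, for $\theta=0,1$ and $n=n(s)$,
\begin{equation}\label{means}
\|k(d;x,y)\|_{H^s\to H^{s+\theta}}\lesssim\int\|k(r)\|_{C^n}\,r^{2-\theta}dr .
\end{equation}
\end{lem}

\begin{proof}
Hadamard's formula \cite[Chapter 4]{Fr} states that for small $|r|$
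$$(D^{-1}\sin rD)(x,y)={\rm sgn}(r)\big(\alpha(x,y)\delta(r^2-d^2)+\alpha_1(r,x,y)1_{d<|r|}\big),$$
with $\alpha>0$ and $\alpha_1$ smooth. By Fourier inversion, $a(D/\lambda)e^{itD}=\int g(r)D^{-1}\sin(rD)dr$, where $g(r)=\lambda^2g_0(\lambda(r-t))$ and $g_0$ is a Schwartz function all of whose moments vanish. Cutting $g$ off smoothly to $|r|\le4T_0$ produces the error term, and leaves
$$k=\frac{\alpha}{2r}\big(g(r)-g(-r)\big)+\int_{|r'|>r}{\rm sgn}(r')\,g(r')\,\alpha_1(r',x,y)\,dr'.$$
The first term obeys the stated bounds by inspection. Since the moments vanish, the second is $O(\lambda(1+\lambda||t|-r|)^{-n})$, and a derivative in $t$ or $r$ costs at most $\lambda$.

Hadamard's formula can also be written, for $r>0$, as
$$\delta(d-r)=\frac{2r}\alpha\Big(D^{-1}\sin rD-\alpha_1\int_0^r\delta(d-r')dr'\Big).$$
Multiplying a kernel by a smooth function is a bounded operation on ${\mathcal L}(H^s,H^{s+\theta})$, as one sees by expanding that function in products of eigenfunctions. Also $D^{-1}\sin rD$ has norm at most $r^{1-\theta}$ in this space. Iterating the Volterra equation shows that $\delta(d-r)$ has norm $O(r^{2-\theta})$, which gives \eqref{means}.
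\end{proof}

\begin{proof}[Proof of Proposition~\ref{kernels}]
The kernels $C_N$ and $R_N$ are dyadic sums, over $\lambda\lesssim N$, of terms $\lambda^{-2}E_\lambda(t)$ and $\lambda^{-1}E_\lambda(t)$ respectively. Only $\lambda\sim M$ occurs in $[C]_M$. This gives \eqref{k1}. For \eqref{k2}, note that the terms of $R_N$ with $\lambda|t|\le1$ have the form $tE_\lambda(0)$. For the other terms, use that a spherical shell of thickness $1/\lambda$ meets a ball of radius $r$ in a set of volume $O(r^2/\lambda)$.

If $\lambda\le\lambda'$, then \eqref{means} with $\theta=1$ bounds $E_\lambda E_{\lambda'}(t)$ by $\lambda'\lambda^3(1+\lambda|t|)^{-1}$. Integration in $t$ gives \eqref{k3}. The bound on $C_N(0)^2$ and the first bound in \eqref{k5} also follow from \eqref{means}. The first bound in \eqref{k4} is Schur's test. For the second, $\CC(0)$ has row integrals $[b]_M$, and it has a radial majorant whose first moment is $\la M^{-1}$.

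It remains to treat $[RC]_M=-\frac12\partial_t[C^2]_M$. For $t>0$ write $\partial_t=(\partial_t+\partial_r)-\partial_r$, and integrate the last term by parts in polar coordinates. This gives the bound $(Mt)^{-1}$ from $C^1$ to $L^\infty$, hence from $H^3$ to $L^2$. We conclude by interpolating with the first bound in \eqref{k5}.
\end{proof}

\section{On the structure of the Gibbs measures}
Let $\beta$ be a cylindrical Brownian motion on $L^2(\M)$, with time parameter $\lambda$. Let $J=J_\lambda=(\partial_\lambda P_\lambda D^{-2})^{1/2}$. This is $\lambda^{-3/2}$ times a smooth multiplier supported in $\lambda\le D\le2\lambda$. Dots denote derivatives in $\lambda$, and integrals in $\lambda$ run over $[1/2,L]$. Set
$$X^\lambda=\int_0^\lambda J\,d\beta,\qquad W^\lambda=\,:\!(X^\lambda)^2\!:\,,\qquad \dot Y^\lambda=J^2:\!(X^\lambda)^3\!:\,,\qquad Y^0=0 .$$
Let $\xi=X^L-Y^L$ and $\bxi=(\xi,\pi)$, where $\pi$ is an independent gaussian field of covariance $P_L$. Let $\bX_1,\bX_2,\dots$ be independent gaussian pairs of covariance $D^{-2}\oplus1$. The aim of this section is the following comparison principle.

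\begin{prop}\label{static}
Let $L\le\infty$, and let $\PP$ be a Banach valued polynomial in $\Pi_{2N}\bu$ of degree at most $5$. Set $\overline\PP_j=\E\,\PP^{(j)}(\bxi)$, where $\PP^{(j)}$ is the $j$th differential. Then
$$\|\PP\|_{L^p(\mu_L)}\la\sum_{j=0}^5\|\overline\PP_j(\bX_1,\dots,\bX_j)\|_2 .$$
\end{prop}

Let $G^\lambda=P_\lambda D^{-2}$ and $b^\lambda=m+6\int(G^\lambda)^3dy$. Introduce the function and the quadratic form
$$U^\lambda=\dot b^\lambda X^\lambda-3W^\lambda\dot Y^\lambda,\qquad {\mathcal B}^\lambda(h)=9\|J(W^\lambda h)\|_{L^2}^2-\int\dot b^\lambda h^2 .$$

\begin{lem}\label{stoch}
In every $\|\cdot\|_p$ we have
\begin{gather*}
\|X^\lambda\|_{L^\infty}\la\lambda^{1/2},\qquad\|W^\lambda\|_{L^\infty}\la\lambda,\qquad\|\dot Y^\lambda\|_{L^\infty}\la\lambda^{-3/2},\\
\|U^\lambda\|_{H^{-3/4}}\la\lambda^{-5/4},\qquad\|{\mathcal B}^\lambda\|_{H^{1/4}\times H^{1/4}}\la\lambda^{-21/20}.
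\end{gather*}
Moreover, uniformly in $L$, $W^L$ is bounded in $C^{-1-\varepsilon}$ and $X^L(Y^L)^j$ is bounded in $C^{-3/5}$ for $j=0,1,2$.
\end{lem}

\begin{proof}
Let $\omega=(\lambda^{-1}+d)^{-1}$. Then $|G^\lambda|\lesssim\omega$, and $J^2$ is dominated by $\lambda^{-3}$ times an average at scale $1/\lambda$. Such averages preserve the powers of $\omega$. By Schur's test, a field of covariance $O(\omega^3)$, tested against $\varphi$, has size $\la\|\varphi\|_{L^2}$. The bounds on $X^\lambda$, $W^\lambda$, $\dot Y^\lambda$ and $W^L$ now follow from Wick's theorem.

The fifth and third chaoses of $U^\lambda$ have covariance $O(\lambda^{-4}\omega^3)$. The first chaos is the image of $X^\lambda$ by the operator $\dot b^\lambda-18J^2\cdot(G^\lambda)^2$. This operator annihilates constants, so its norm from $H^1$ to $L^2$ is $O(\lambda^{-2})$. Hence $\|\Pi_KU^\lambda\|_{L^2}\la\min(K^{3/2}\lambda^{-2},\lambda^{-1/2})$, which proves the bound on $U^\lambda$.

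Up to sign, the same operator is the mean of ${\mathcal B}^\lambda$. On bounded functions, the fourth and second chaoses of ${\mathcal B}^\lambda$ have variances $O(\lambda^{-6}\iint\omega^4)$ and $O(\lambda^{-4}\iint\omega^2)$. Summing over eigenfunctions, ${\mathcal B}^\lambda$ is $O(\lambda^{-2})$ on $H^5$. We interpolate with the trivial bound $\la\lambda^{-1}$ on $L^2$.

Finally, let $\mathsf D$ be the Malliavin derivative and $\mathsf D^*$ its adjoint. Dropping the index $L$, at each point
$$XY^j=\mathsf D^*(Y^j\,\mathsf DX)+jY^{j-1}\langle\mathsf DX,\mathsf DY\rangle .$$
Test against $\varphi=P_K(x_0,\cdot)$. Since $\mathsf D^*$ is bounded on chaoses of bounded order, the first term has size $(\iint|\varphi(x)\varphi(y)|d^{-1})^{1/2}\lesssim K^{1/2}$. The bracket equals $3\iint(J^2\cdot G^\lambda)(x,y)W^\lambda(y)\,dy\,d\lambda$. Tested against $\varphi$ it has size $\int\lambda^{-2}\min(K,\lambda)d\lambda\lesssim\log 2K$. So it lies in $C^{-\varepsilon}$, and can be multiplied by $Y\in C^{1/4}$.
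\end{proof}

\begin{lem}\label{var}
For $0<\varepsilon<1/20$ there are $c,C>0$ such that, for $L<\infty$ and bounded continuous $f$,
$$\log\int e^fd\nu_L\le C+\E\sup_z\big(f(\xi+z)-c\|z\|_{H^{1-\varepsilon}}^2\big).$$
\end{lem}

\begin{proof}
For an adapted drift $\theta$ put $h^\lambda=\int_0^\lambda J\theta$ and $h=h^L$, and let
$${\mathcal J}(\theta)=\E\Big[V(X^L+h)+\frac12\int\|\theta\|_{L^2}^2\Big].$$
The Bou\'e-Dupuis formula \cite{BD,HW} states that
$$-\log\E\, e^{(f-V)(X^L)}=\inf_\theta\big({\mathcal J}(\theta)-\E f(X^L+h)\big).$$
The infimum may be taken over square integrable drifts or over bounded ones. We use drifts having all moments.

{\bf First step: an identity for ${\mathcal J}$.}
Put $\kappa=\theta+J:\!(X^\lambda)^3\!:$ and $z^\lambda=h^\lambda+Y^\lambda=\int_0^\lambda J\kappa$, so that $X^L+h=\xi+z^L$. Write $h^\flat=P_{\lambda/2}h^\lambda=P_{\lambda/2}h$ and $h^\sharp=h^\lambda-h^\flat$, and likewise for $z$ and $Y$. We have
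$$V(X^L+h)-V(X^L)=\int:\!(X^L)^3\!:h+\tfrac32W^Lh^2+X^Lh^3+\tfrac14h^4+b^LX^Lh+\tfrac12b^Lh^2 .$$
In the second term insert $h^2=2\int(h^\flat+h^\sharp)\dot h\,d\lambda$. Wick powers of $X^\lambda$ are martingales, so under the expectation their index can be lowered from $L$ to $\lambda$. We do this everywhere except in the term containing $z^\sharp\dot z$. Set $\ell=\kappa+3J(W^\lambda h^\flat)$ and complete the squares. We find
$${\mathcal J}(\theta)={\mathcal J}_0+\E\Big[\frac12\int\|\ell\|_{L^2}^2+\frac14\|h\|_{L^4}^4+{\mathcal R}\Big],$$
where ${\mathcal J}_0$ does not depend on $\theta$ and
\begin{align*}
{\mathcal R}={}&\frac12\langle m,h^2\rangle+\frac12\int\big(\langle\dot b^\lambda,h^2-(h^\flat)^2\rangle-{\mathcal B}^\lambda(h^\flat)\big)d\lambda\\
&+\int\big(\langle U^\lambda,z^\lambda\rangle+\langle J(b^\lambda X^\lambda-3W^\lambda Y^\sharp),\kappa\rangle\big)d\lambda\\
&+\langle X^L,h^3+(Y^L)^3\rangle+3\int\langle W^L,z^\sharp\dot z\rangle d\lambda .
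\end{align*}

{\bf Second step: estimate for ${\mathcal R}$.}
Let $\Upsilon\ge1$ denote random variables, independent of $\theta$, whose moments are bounded uniformly in $L$. Put $a=1+\|h\|_{L^4}$ and $A^2=1+\int\lambda^{-2\varepsilon}\|\kappa\|_{L^2}^2$. Then
$$\|z^\lambda\|_{H^{1-\varepsilon}}\lesssim A,\qquad\|z^L\|_{L^4}\le\Upsilon a,\qquad A^2\lesssim\int\|\ell\|_{L^2}^2+\Upsilon a^2 .$$
By Lemma~\ref{stoch} and $|\dot b^\lambda|\lesssim1/\lambda$, the first line of ${\mathcal R}$ is at most $\Upsilon\|h\|_{H^{1/4}}^2\le\Upsilon a^{4/3}A^{2/3}$. The second line is at most $\Upsilon A$. Expanding $h=z^L-Y^L$, the cubic term is at most $\Upsilon a^2\|z^L\|_{H^{2/3}}\le\Upsilon a^{9/4}A^{3/4}$.

Split the last integral at a point $\lambda_0$. The part $\lambda>\lambda_0$ is at most
$$\Upsilon A\int_{\lambda_0}^L\lambda^{-3/2+3\varepsilon}\|\kappa\|_{L^2}\,d\lambda\le\Upsilon\lambda_0^{-1/2}A^2 .$$
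For the other part we use $\int^{\lambda_0}z^\sharp\dot z=\frac12(z^{\lambda_0})^2-\int^{\lambda_0}z^\flat\dot z$, together with $\|z^\flat\|_{L^2}\le\Upsilon a$ and $\|z^{\lambda_0}\|_{L^2}\lesssim\Upsilon a+\lambda_0^{\varepsilon-1}A$. This gives the bound $\Upsilon(\lambda_0^{-1/2}A^2+\lambda_0^2a(a+A))$, in which the first summand is absent if $\lambda_0=L$. Take $\lambda_0=\min(L,C\Upsilon^2)$ with $C$ large. Young's inequality yields
$$|{\mathcal R}|+cA^2\le\Upsilon+\frac14\int\|\ell\|_{L^2}^2+\frac18\|h\|_{L^4}^4 .$$
In particular ${\mathcal J}(\theta)\ge{\mathcal J}_0-C+c\,\E\|z^L\|_{H^{1-\varepsilon}}^2$.

{\bf Third step: a good drift.}
It remains to show that $\inf{\mathcal J}\le{\mathcal J}_0+C$. Define $\kappa=-3J(W^\lambda h^\flat)$ when $\|W^\lambda\|_{L^\infty}\le\lambda^{3/2}$, and $\kappa=0$ otherwise. This is a linear differential equation for $z$, with $\|\dot z\|_{L^\infty}\lesssim\lambda^{-3/2}\|h^\lambda\|_{L^\infty}$. By Gronwall's lemma $\|h^\lambda\|_{L^\infty}\le\Upsilon$. At scale $\lambda$, the function $\ell$ vanishes outside an event of probability $O(\lambda^{-\infty})$. Hence ${\mathcal J}(\theta)\le{\mathcal J}_0+C$.
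\end{proof}

\begin{proof}[Proof of Theorem~\ref{tight}]
By Lemma~\ref{var}, Jensen's inequality and Kantorovich duality, there is a coupling in which
\begin{equation}\label{coupling}
u=X^L-Y^L+z\ \text{ has law }\nu_L,\qquad\E\|z\|_{H^{3/4}}^2\le C .
\end{equation}
Tightness follows. Passing to the limit in the joint law, \eqref{coupling} also holds for $L=\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{static}]
Let $\PP^*$ be the sum over $j$ of the $L^2$ norms of $\PP^{(j)}(\bxi)(\bX_1,\dots,\bX_j)$ with respect to the $\bX_i$ alone. On the unit ball of the Cameron-Martin space, a multilinear map is bounded by its $L^2$ norm on independent gaussian vectors. So Taylor's formula gives
$$\|\PP(\xi+z,\pi)\|\lesssim(1+N^\varepsilon\|z\|_{H^{1-\varepsilon}})^5\,\PP^* .$$
Fix $\pi$ and apply Lemma~\ref{var} to the truncations of $f=N^{-\varepsilon}(\|\PP(\cdot,\pi)\|/\E_\beta\PP^*)^{1/5}$. We get $\int e^fd\nu_L\le C$, whence $\|\PP\|_{L^p(\mu_L)}\la\|\PP^*\|_p$. This extends to $L=\infty$ by Fatou's lemma, since the law of $\Pi_{2N}\bxi$ does not depend on $L\ge2N$.

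We now use two classical gaussian inequalities. The Maurey-Pisier inequality \cite{Pi} says that $\|\Psi(g)-\E\Psi(g)\|_p\le C\|\Psi'(g)g'\|_p$ for a Banach valued $\Psi$, where $g'$ is an independent copy of the gaussian vector $g$. Anderson's inequality \cite{An} says that the moments of a seminorm of a centered gaussian vector increase with the covariance.

Take $g=(\beta,\pi)$. The differential of $\Pi_{2N}\bxi$ maps the Cameron-Martin space into $H^1\times L^2$, with norm at most
$$C+C\int_{1/2}^{2N}\lambda^{-2}\|W^\lambda\|_{L^\infty}d\lambda ,$$
which is $\la1$ in every $\|\cdot\|_p$. Applying Anderson's inequality conditionally on $g$, and then H\"older's inequality, we obtain
$$\|(\PP^{(j)}(\bxi)-\overline\PP_j)(\bX_1,\dots,\bX_j)\|_p\la\|\PP^{(j+1)}(\bxi)(\bX_1,\dots,\bX_{j+1})\|_{2p}.$$
We conclude by descending induction on $j$ and hypercontractivity.
\end{proof}

To compute the means $\overline\PP_j$ we need the low order moments of the free evolution of $\bxi$. Write $\Xi=S(t)\bxi=X-Y$, where $X=S(t)(X^L,\pi)$ and $Y=\cos(tD)Y^L$.

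\begin{lem}\label{moments}
Let $N'\ge2N$ and $|t|\le T_0$. Pointwise, $\|Y_N\|_p\lesssim1$ and $\|[Y]_M\|_p\la M^{-1/2}$. We have $\E W_N(\Xi)=\E Y_N^2$, and $\Gamma_N:=\E\,\Xi_N(t,x)\xi_{N'}(y)=C_N+O(1)$. Moreover
$$\big|\E\,\Xi_N(t,x)F_{N'}(\xi)(y)\big|+\big|\E\,W_N(\Xi)(t,x)\,(3W_{N'}(\xi)+b_{N'})(y)-6C_N^2\big|\la|t|^{-1}.$$
\end{lem}

\begin{proof}
Let an index $i$ stand for a point $(t_i,x_i)$ together with a cutoff $N_i\le N'$. Put
$$k_i=P_{N_i}\cos(t_iD)J^2\delta_{x_i},\qquad c_i=P_{N_i}\cos(t_iD)G^\lambda\delta_{x_i}.$$
Then $Y_i=\int\langle:\!(X^\lambda)^3\!:,k_i\rangle d\lambda$, and only $\lambda\le2N'$ contributes. Sobolev embedding and Lemma~\ref{param} give
\begin{gather*}
\|k_i\|_{L^2}\lesssim\lambda^{-3/2},\qquad\|k_i\|_{L^\infty}\lesssim(\lambda|t_i|)^{-1},\\
\|c_i\|_{L^q}\la\lambda^{1-3/q}\ \ (3\le q\le6),\qquad\|c_i\|_{L^\infty}\la|t_i|^{-1}.
\end{gather*}
The first assertions follow, since $X$ and $Y$ lie in different chaoses. The last one reduces to the bound $\la|t|^{-1}$ for the fourth cumulants of $X$ and $Y$, when one of the four times equals $t$.

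The cumulant of $(X_1,X_2,X_3,Y_4)$ is $6\iint c_1c_2c_3k_4\,dy\,d\lambda$. Put the factor at time $t$ in $L^\infty$. The inner integral is then $\la(\lambda|t|)^{-1}$, as required. By gaussian integration by parts, the other cumulants are sums of terms of the form $\E\,Z_{13}Z_{24}$ or $\E\,Z_{12}Y_3Y_4$, and of moments of $Y$, where
$$Z_{ij}=\langle\mathsf DX_i,\mathsf DY_j\rangle=3\int\langle W^\lambda,c_ik_j\rangle d\lambda .$$
The Hardy-Littlewood-Sobolev inequality gives $\|Z_{ij}\|_2\lesssim\int\|c_i\|_{L^6}\|k_j\|_{L^2}d\lambda\la1$.
\end{proof}

We record two further facts, in which $X_i$ is the first component of $P_{N'}\bX_i$.

(D1) \emph{Inside any seminorm, $X_1X_2X_3$ and $X_1$ may be replaced by an independent white noise, in the sense of $\la$.} Indeed, decompose the product dyadically and condition on the two factors of lowest frequency. If the third has frequency $K$, their product is $\la K$ in $L^\infty$. So the conditional covariance is $\la1$, and Anderson's inequality applies. Together with Proposition~\ref{static}, this gives
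\begin{equation}\label{force}
\|\langle F_N(u),\varphi\rangle\|_{L^p(\mu_L)}\la\|\varphi\|_{L^2}.
\end{equation}

(D2) By \eqref{k1} and \eqref{k2}, the function
$$\eta(t,x,x')=\int R_N(t,x,y)\Gamma_N(t,x',y)X_1(y)X_2(y)\,dy$$
has size $\la(|t|+1/N)^{-1}$ at each point. Hence $\|\eta\|_{L^1_tL^\infty_{x,x'}}\la1$ in every $\|\cdot\|_p$.

\section{Estimates for $\int B(t,u(t))dt$}
In this section $\bu$ is a Gibbs solution at level $L\le\infty$, and $I=[t_0,t_1]$ has length $\tau\le T_0$. Let $\LL(t)$, $t\in I$, be deterministic operators from $L^2(\M)$ to a Hilbert space. We set
$$|\LL|=\sup_t\|\LL(t)\|_{HS},\qquad|\LL|_\flat=\sup_{t,A}\|\LL(t)AD^{-1}\|_{HS}.$$
Here $A$ ranges over the multiplications by functions bounded by $1$, and over the operators with $\|A\|_{L^2\to L^2}+\|A\|_{H^1\to L^\infty}\le1$. The key estimate is the following.

\begin{prop}\label{cubic}
We have
\begin{align}
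\Big\|\int_I\LL(t)[F]_M(u(t))dt\Big\|_p&\la(1+\Theta)^{1/2}\big((\tau/M)^{1/2}|\LL|+|\LL|_\flat\big),\label{c1}\\
\Big\|\int_I\langle[F]_M(u(t)),\varphi\rangle dt\Big\|_p&\la(1+\Theta)^{1/2}\big((\tau/M)^{1/2}+\tau^2\big)\|\varphi\|_{L^\infty}.\label{c2}
\end{align}
\end{prop}

The next lemma reduces time integrals to fixed time quantities.

\begin{lem}\label{corr}
Let $B(t,u)$ be a Banach valued polynomial in $\Pi_{4M}u$ of degree at most $3$, whose multilinear norms on $L^2$ are $O(M^C)$. Define
\begin{gather*}
G_s(\bu)=\int_s^{t_1}B(t,S(t-s)\bu)dt,\\
H_s(\bu)=\int_s^{t_1}B'(t,S(t-s)\bu)\frac{\sin(t-s)D}{D}P_LF_{N'}(u)dt .
\end{gather*}
If $N'=(4M)^A$, with $A$ large in terms of $p,\delta,k,C$, then
$$\Big\|\int_IB(t,u(t))dt-G_{t_0}(\bu(t_0))+\int_IH_s(\bu(s))ds\Big\|_p\lesssim(1+\Theta)^{1/2}M^{-10}.$$
\end{lem}

\begin{proof}
Let $e(s)=\Pi_{4M}e_{N'}(t_0,s)$. The process $(\tilde u,\tilde\pi)=\Pi_{4M}\bu-(0,e)$ is $C^1$, and it solves
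$$\partial_s\tilde u=\tilde\pi+e,\qquad\partial_s\tilde\pi=-D^2\tilde u-\Pi_{4M}P_LF_{N'}(u).$$
Differentiate $G_s$ along this process and integrate over $I$. We obtain the claimed identity, up to polynomials in $\Pi_{4M}\bu$, $\Pi_{4M}F_{N'}$ and $e$ whose monomials have degree between $1$ and $3$ in $e$. By \eqref{rate} and \eqref{force}, we have $\|e\|_1\lesssim\Theta M^kN'^{-\delta}$ and $\|e\|_q\la M^4$ for all $q$. Interpolation gives $\|e\|_q\lesssim(1+\Theta)^{1/6}M^{k+4}N'^{-c}$ with $c=c(q,\delta)>0$. The lemma follows from H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cubic}]
If $\tau\le1/M$, then \eqref{force} suffices. Otherwise normalize $|\LL|=1$, and apply Lemma~\ref{corr} to $B=\LL(t)[u^3-3\sigma u]_M$. With $r=t-s$,
$$H_s(\bu)=3\int_s^{t_1}\LL(t)\big[W(S(r)\bu)\;R(r)F_{N'}(u)\big]_M\,dt .$$
We call the two factors of $W$ outer, and the three factors of $F_{N'}$ inner. Since $\bu(s)$ has law $\mu_L$, Proposition~\ref{static} applies to $G_{t_0}$ and $H_s$. These polynomials are odd and the law of $\bxi$ is symmetric, so only odd $j$ occur.

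{\bf First step: estimate for $G_{t_0}$.}
Each product in $\overline G_3$ has a factor of frequency $M$. By \eqref{k1} and Schur's test, its variance is $\la\iint_{I^2}(1+M|t-s|)^{-1}\la\tau/M$. The term $\overline G_1$ involves the operator $3[\E(Y^2)P]_M$, whose norm from $H^1$ to $L^2$ is $\la M^{-1/2}$. Thus $G_{t_0}$ has size $\la(\tau/M)^{1/2}$.

{\bf Second step: estimate for $\overline H_5$ and $\overline H_3$.}
If $\zeta$ is a white noise, then $R_N(r)\zeta$ is dominated by the free wave $P_NS(r)\bX_3$. So by (D1), $\overline H_5$ obeys the bound found for $\overline G_3$. In $\overline H_3$ one pair of factors is averaged, and there are three cases.

An inner pair, combined with the linear part of $F_{N'}$, gives the coefficient $3\E Y_{N'}^2+b_{N'}$. This is $\la1$, and (D1) applies as before. An outer pair gives the operator $[\E(Y^2)R]_M$, which is $\la M^{-1/2}$ on $L^2$; by (D1) its contribution is $\la\tau M^{-1/2}$.

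A mixed pair gives terms
$$\int_s^{t_1}\LL(t)\big(\eta(r,x,x)\,P_NS(r)\bX_3\big)dt,\qquad N=M,2M .$$
Conditioning on $\eta$ and using (D2), these are $\la|\LL|_\flat$. When $\LL=\langle\cdot,\varphi\rangle$ they are also $\la\tau\|\varphi\|_{L^\infty}$. Indeed, the row and column integrals of $|R_N\Gamma_N|$ are $\la1$. Hence, at fixed $r$, the covariance of $\eta(r,x,x)$ is $\la1$ in $L^{3/2}(\M^2)$, while that of $P_NS(r)\bX_3$ is $\la1$ in $L^3(\M^2)$.

{\bf Third step: the linear part.}
In $\overline H_1$ four factors are averaged, and we use Lemma~\ref{moments} and \eqref{k2}. If the remaining factor is outer, it is multiplied by a function which is $\la1$. If it is inner, it is acted upon by $18[RC^2]_M(r)$, plus kernels which are $\la|r|^{-1}|R_N(r)|$. The latter are $\la1$ on $L^2$, and $\la|r|^{-1/2}$ from $H^1$ to $L^\infty$. Altogether,
$$H_s(\bu(s))=-\int_s^{t_1}\LL(t)\,\partial_t\CC(t-s)\,u_{N'}(s)\,dt$$
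up to an error $\la(\tau/M)^{1/2}+|\LL|_\flat$. In the scalar case $|\LL|_\flat$ may be replaced by $\tau\|\varphi\|_{L^\infty}$. An integration by parts gives
\begin{multline*}
\int_{t_0}^t\partial_t\CC(t-s)u_{N'}(s)ds\\
=-\CC(0)u_{N'}(t)+\CC(t-t_0)u_{N'}(t_0)+\int_{t_0}^t\CC(t-s)\pi_{N'}(s)ds .
\end{multline*}
Apply $\LL(t)$ and integrate in $t$. By \eqref{k4}, the last two terms contribute $\la1/M$. The first cancels the remaining part $[bu]_M$ of $[F]_M$, up to an error $\la1/M$. Since $1/M\le(\tau/M)^{1/2}$, the proof is complete.
\end{proof}

\begin{cor}\label{uniform}
For $|t-s|\le1$ we have $\big\|\,\|e_N(s,t)\|_{H^{-4}}\big\|_p\le C_pN^{-1/4}$, where $C_p$ depends neither on $L$ nor on the solution.
\end{cor}

\begin{proof}
Cover $[s,t]$ by intervals of length about $T_0M^{-1/3}$. Apply \eqref{c2} to each eigenfunction, and sum over $M\ge N$. This proves the bound with an extra factor $(1+\Theta)^{1/2}$. In particular the best constant $\Theta$ in \eqref{rate} for $(\delta,k)=(1/4,4)$ is finite. The same argument then gives $\Theta\le C(1+\Theta)^{1/2}$, so that $\Theta\le C$.
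\end{proof}

We turn to the quadratic estimates, for $L=\infty$. Let $W_N=W_N(u(t))$, and define the operator ${\mathcal N}f=W_Nf-2u_NP_Q(u_Nf)$. The subtracted term removes the resonance in which $f$ is correlated with $u$. Fix a bounded function $\chi$ on $I$ and two signs, and set
$${\mathcal T}(A)=\int_I\chi(t)\,\Pi_Ke^{\pm itD}A(t)e^{\pm itD}\Pi_{K'}\,dt .$$

\begin{prop}\label{quad}
The following bounds hold in every $\|\cdot\|_p$, for $u$ and also with $u$ replaced by $X$:
\begin{gather}
\|\Pi_K[W]_M(t)\|_{L^2}\la\frac{K^{3/2}}{M^{1/2}},\qquad\Big\|\int_I\chi\,e^{\pm itD}\Pi_K[W]_M\,dt\Big\|_{L^2}\la1+\frac K{M^{1/2}},\label{q1}\\
\|{\mathcal T}(W_N)\|\la(KK')^{1/2},\qquad\|{\mathcal T}({\mathcal N})\|\la\frac{(KK')^{1/2}}Q\quad\text{if }K,K'\ge Q^5 .\label{q2}
\end{gather}
Moreover, restricted to output frequencies above $K/10$ and input frequencies above $K'/10$,
\begin{equation}\label{q3}
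\|{\mathcal T}(X_N)\|\la(K/K')^{1/2}+(K'/K)^{1/2}.
\end{equation}
\end{prop}

\begin{proof}
{\bf First step: reduction to decoupled terms.}
The first bound in \eqref{q1} follows from Proposition~\ref{static}, Lemma~\ref{moments}, and \eqref{k1} with $j=1$. For the other bounds on $u$, apply Lemma~\ref{corr} (with a parameter larger than all the frequencies) and then Proposition~\ref{static}. By (D1), the term $\overline H_4$ and the part of $\overline H_2$ with an inner pair averaged are dominated by $\overline G_2$, computed on a subinterval. A mixed pair produces multiplication by $\eta(r,x,x)$, or the kernel $P_Q(x,x')\eta(r,x,x')$ and its transpose. By (D2) these contribute $\la1$. By Lemma~\ref{moments} and \eqref{k2}, so does $\overline H_0$. Finally $\overline G_0$ is $O(1)$ for $W_N$, and $\la Q^3$ for ${\mathcal N}$.

It remains to estimate $\overline G_2$, which is built from two independent free waves $X_i=P_NS(t)\bX_i$. For $X$ in place of $u$ there is no $H_s$, and the Maurey-Pisier inequality leads to the same terms.

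{\bf Second step: the decoupled terms.}
By \eqref{k3}, the covariance of $[X_1X_2]_M$ on $L^2(I\times\M)$ is $\la M^{-1}D^{-1}$. Since $\|\Pi_KD^{-1/2}\|_{HS}\lesssim K$, this gives \eqref{q1}.

For \eqref{q2} we use the iterated noncommutative Khintchine inequality \cite{HP} (see also \cite{DNY}). Consider a matrix which is multilinear in independent gaussian vectors, and view it as a tensor in these vectors, its input $f$ and its output $g$. The inequality says that, up to logarithms of the dimension, its norm is bounded by the largest operator norm of the flattenings of the tensor which separate $f$ from $g$. Our tensor is
$$\int_I\chi\,\big\langle(X_1X_2-X_1P_QX_2-X_2P_QX_1)f,g\big\rangle dt ,$$
where $f$ and $g$ are free waves. Let $A_f$ be the map which sends $X_2\otimes f$ to the product $X_2f\in L^2(I\times\M)$, and define $A_g$ similarly. The kernel of $A_fA_f^*$ is the product of the covariance of $X_2$ with $\Pi_{K'}e^{\pm i(t-s)D}$. The latter is dominated by a dyadic sum of kernels $E_\lambda$ with $\lambda\lesssim K'$. So \eqref{k3} gives
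\begin{equation}\label{AA}
A_fA_f^*\la K'D^{-1},\qquad A_gA_g^*\la KD^{-1}.
\end{equation}

Consider the flattening $(X_1,g)\,|\,(X_2,f)$. The first two terms give $A_g^*\chi(1-P_Q)A_f$, of norm $\la(KK')^{1/2}/Q$. The third is bounded by $\sup|P_Q(x,x')|\lesssim Q^3$.

Consider next the flattening which isolates $g$. For $X_1X_2$, its square is bounded by the Schur norm of $(|t|+d)^{-2}\sum_{\lambda\lesssim K'}|E_\lambda|$, which is $\la K'$ by \eqref{k1}. For the other two terms, at fixed $t$ it is bounded by $\|gP_Q\|_{HS}\|A_f(t)\|\la Q^{3/2}K'^{1/2}\|g\|_{L^2}$.

The two remaining flattenings are symmetric to these. This proves the bound on ${\mathcal T}({\mathcal N})$, and omitting $P_Q$ gives the bound on ${\mathcal T}(W_N)$. Finally, the two flattenings of ${\mathcal T}(X_N)$ are bounded by \eqref{AA}, which gives \eqref{q3}.
\end{proof}

\section{Some pathwise results}
In this section $L=\infty$ and $T=T_0/2$. Its purpose is to prove local uniqueness.

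\begin{prop}\label{uniq}
Two Gibbs solutions $\bu,\bu'$ with $\bu(0)=\bu'(0)$ almost surely coincide on $[0,T/2]$.
\end{prop}

Enlarge the probability space so that \eqref{coupling} holds for $u(0)$, with $(X^\infty,Y^\infty,z)$ independent of $\pi(0)$. Set
$$X=S(t)(X^\infty,\pi(0)),\qquad\XX_N=W_N(X),\qquad w=u-X,\qquad v=u-u'.$$
Primes refer to $u'$, and all statements about $u$ hold for $u'$ too. Cutoffs $\chi,\tilde\chi$ belong to $C_c^\infty(-T,T)$, with $\tilde\chi=1$ near the support of $\chi$. Lebesgue norms of these random fields are taken over $[-T,T]\times\M$. From now on the constants may be random, and moment bounds are turned into almost sure bounds by the Borel-Cantelli lemma.

Let $\tau$ be the variable dual to $t$, and let $\Lambda=|(1+i\tau)^2+D^2|^{1/2}$. Let $S_K$ be the projection on $|\tau|+D\le K$, and let $\Delta_K=S_K-S_{K/2}$. Define
$$\|f\|_{Z^s}=\|(|\tau|+D)^s\Lambda f\|_{L^2},\qquad\|g\|_{Z_*^s}=\|(|\tau|+D)^s\Lambda^{-1}g\|_{L^2},$$
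and put $Z=Z^0$, $Z_*=Z_*^0$. On the range of $\Delta_K$ we have $K^{1/2}\lesssim\Lambda\lesssim K$, and $\Lambda\sim K$ where $D\le K/4-1$. In particular
\begin{equation}\label{ell}
\|(1-S_{16N})P_Nf\|_{L^2}\lesssim N^{s-1}\|f\|_{Z^{-s}},\qquad0\le s<1 .
\end{equation}
Functions in $C^3$ are multipliers of $Z^s$ and $Z^s_*$ for $|s|\le1$. This follows by interpolation and duality, since their commutators with the wave operator have order one. For $\gamma\ge1$, the causal operator ${\mathcal I}_\gamma=((\partial_t+\gamma)^2+D^2)^{-1}$ satisfies
\begin{equation}\label{duh}
\|{\mathcal I}_\gamma\|_{Z_*^s\to Z^{s-a}}\lesssim\gamma^{-a},\qquad\|{\mathcal I}_\gamma\|_{Z_*^{-a}\to L^2}\lesssim\gamma^{a-1},\qquad0\le a\le1/2 .
\end{equation}
Let $1_\pm$ be the indicator of $\pm t>0$. By Corollary~\ref{uniform}, $\chi1_\pm F_N(u)$ converges in $H^{-5}(\R\times\M)$, at a rate $\la N^{-1/4}$, to a limit $\chi1_\pm F$. Moreover
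\begin{equation}\label{eq}
(\partial_t^2+D^2)\,1_\pm(u-S(t)\bu(0))=-1_\pm F .
\end{equation}

\begin{lem}\label{bounds}
Almost surely $\chi w\in Z^{-s}$ and $\chi1_+v\in Z^{-s}$ for all $s>1/2$, and
\begin{gather}
\|u_N\|_{L^\infty}+\|X_N\|_{L^\infty}\la N^{1/2},\qquad\|v_N\|_{L^\infty}+\|w_N\|_{L^4\cap L^\infty L^2}\la1,\label{b1}\\
\|\Delta_K\chi1_\pm(F-F_N)\|_{Z_*}\la1+KN^{-1/2},\label{b2}\\
\|\Delta_K\chi[W]_M\|_{Z_*}\la\min\big(K^{-1/2}+(K/M)^{1/2},\,KM^{-1/2}\big),\label{b3}\\
\|\chi W_N\|_{Z\to Z_*}\la1,\qquad\|(1-S_{Q^5})\chi{\mathcal N}(1-S_{Q^5})\|_{Z\to Z_*}\la Q^{-1},\label{b4}\\
\|\Delta_K\chi X_N\Delta_{K'}\|_{Z\to Z_*}\la\min(K,K')^{-1}.\label{b5}
\end{gather}
The bounds on $W$ also hold for $\XX$.
\end{lem}

\begin{proof}
The first bound in \eqref{b1} follows from Proposition~\ref{static}. Discarding negligible terms, it implies
\begin{equation}\label{prod}
\|\Pi_K(u_N\Pi_{K'}f)\|_{L^2}\la\max(K,K')^{1/2}\|f\|_{L^2},
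\end{equation}
and the same holds for $X_N$.

A function $f$ in the range of $\Delta_K$ is a superposition of modulated free waves:
$$f=\sum_\pm\int_{|\omega|\le K}e^{i\omega t}e^{\pm itD}f_\omega^\pm\,d\omega,\qquad\int\langle\omega\rangle\|f_\omega^\pm\|_{L^2}^2d\omega\lesssim K^{-1}\|f\|_Z^2 .$$
We absorb $e^{i\omega t}$ in the time weight and apply the Cauchy-Schwarz inequality in $\omega$. Then \eqref{q1} gives \eqref{b3}, and \eqref{q2} gives \eqref{b4} for each pair of dyadic blocks. The blocks with $\max(K,K')\ge(NQ)^4$ are summed by means of the first bound in \eqref{b1}. Likewise \eqref{q3} gives \eqref{b5}. The low spatial frequencies excluded from \eqref{q3} are covered by \eqref{prod}, because there $\Lambda\sim K$ or $\Lambda\sim K'$.

Next take $\LL(t)=\chi e^{i\omega t}e^{\pm itD}\Pi_K$ in \eqref{c1}. Then $|\LL|\lesssim K^{3/2}$, and splitting $D^{-1}$ at frequency $K$ shows that $|\LL|_\flat\lesssim K^{1/2}$. Summing over $N\le M\le K^C$, and using Corollary~\ref{uniform} for larger $M$, we obtain \eqref{b2}. With $N=K^{1-\varepsilon}$ this gives $\|\Delta_K\chi1_\pm F\|_{Z_*}\la K^{1/2}$. Indeed $\|F_N\|_{L^2}\la N^{3/2}$, and up to negligible terms $\Delta_K\chi1_\pm F_N$ lives where $\Lambda\sim K$. By \eqref{eq}, $\chi1_\pm(u-S(t)\bu(0))\in Z^{-s}$ for $s>1/2$.

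Now take $\LL(s)f=\big((P_K-P_{K/2})D^{-1}\sin((t-s)D)f\big)(x)$ in \eqref{c1}. Here $|\LL|\lesssim K^{1/2}$, and $|\LL|_\flat\la1$ by \eqref{k2} with $j=0,1$. Only $K^{1-\varepsilon}\le M\le K^C$ matter, so Duhamel's formula gives $\|u_N-P_NS(t)\bu(0)\|_{L^\infty}\la1$. The assertions on $v$ follow by subtraction. Those on $w$ follow from $S(t)\bu(0)-X=\cos(tD)(z-Y^\infty)$, the embedding $H^{3/4}\subset L^4$, and Lemma~\ref{moments}.
\end{proof}

The next two lemmas compare $W_N$ with gaussian objects, and compute the resonant products of the latter. We fix $k=20$, and $H^{-k}$ now stands for $H^{-k}(\R\times\M)$.

\begin{lem}\label{approx}
For every $Q$ there are $\bar w,\bar r$ with $\|\bar w\|_{C^k}+\|\bar r\|_{L^2}\lesssim Q^C$ such that, for all $N\ge Q^{32}$,
$$\|\chi(W_N-\XX_N-2\bar wX_N)-\bar r\|_{Z_*}\la Q^{-1}.$$
\end{lem}

\begin{proof}
Let $K_0=Q^4$, $\bar w=S_{K_0}(\tilde\chi w)$ and ${\mathcal E}_N=\chi(W_N-\XX_N-2\bar wX_N)$. We take $\bar r={\mathcal E}_{Q^{32}}$. By \eqref{b3}, $S_{K_0}({\mathcal E}_N-\bar r)$ has the required size. Frequencies above $N^4$ are handled by \eqref{b1}. So it suffices to show that $\|\Delta_K{\mathcal E}_N\|_{Z_*}\la Q^{-1}$ for $K>K_0$.

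By \eqref{b3} we may assume that $N\le K^{3/2}$, at the cost of $K^{-1/4}$. Now
$${\mathcal E}_N=\chi w_N^2+2\chi X_NP_N(1-S_{K_0})(\tilde\chi w).$$
By \eqref{b1}, the first term contributes $K^{-1/2}$. By \eqref{b5} and \eqref{ell}, the second contributes
$$K^{-1/2}+\sum_{K_0<K'\le16N}\frac{K'^{1/2}}{\min(K,K')}\lesssim K_0^{-1/2}+K^{-1/4}.\qedhere$$
\end{proof}

\begin{lem}\label{loops}
Let $X^{(1)}=X$ and $X^{(2)}=\XX$. For $N\ge4M$ set
$${\mathcal L}^{ij}q=\chi[X^{(i)}P]_M\,{\mathcal I}_\gamma(\chi X_N^{(j)}q).$$
Almost surely, uniformly in $\gamma$, we have $\|{\mathcal L}^{ij}\|_{L^2H^k\to L^2H^{-k}}\la M^{-1/12}$ for $(i,j)\ne(2,2)$, and
$$\|9{\mathcal L}^{22}q-\chi^2[b]_Mq\|_{H^{-k}}\la M^{-1/12}\|q\|_{L^2H^k}+(\gamma/M)^{1/2}\|q\|_{L^2}.$$
\end{lem}

\begin{proof}
Expand $X^{(i)}(t,x)X^{(j)}(s,y)$ by Wick's theorem. The term with $n$ contractions carries the kernel $e^{-\gamma(t-s)}{\mathsf K}$, where ${\mathsf K}=(RC^n)(t-s)$.

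For $n\le1$ we estimate the Hilbert-Schmidt norm, so the exponential may be dropped. Fix $t,s$, and test against eigenfunctions $\varphi(x)$ and $\varphi'(y)$. The second moment is bounded by a constant times the one obtained when the two remaining Wick powers are independent. It is therefore
$$\la\|\varphi\|_{C^2}^2\|\varphi'\|_{C^2}^2\,\|D^{-a}{\mathsf K}D^{-a'}\|_{HS}^2 ,$$
where each of the exponents $a,a'$ is $1/2$ for a square, and $1$ for a power of degree at most one. By Proposition~\ref{kernels} this operator always gains two derivatives, whereas any gain above $3/2$ suffices. At the cost of a quarter of a derivative, the increment $[\,\cdot\,]_M$ gains $M^{-1/4}$ when it falls on $R$ or on a Wick power. It gains $(M|t-s|)^{-1/12}$ when it falls on $RC$, by \eqref{k5}. We then sum over the eigenfunctions and integrate in $t$ and $s$.

The term $n=2$ occurs only for $i=j=2$. With $p=\chi q$, nine times this term is $\chi$ times
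$$-\int_0^\infty e^{-\gamma r}\partial_r\CC(r)p(t-r)dr=\CC(0)p(t)-(\gamma+\partial_t)\int_0^\infty e^{-\gamma r}\CC(r)p(t-r)dr .$$
Only $r\le T_0$ matters. We conclude by \eqref{k4} and its adjoint.
\end{proof}

For $Q^5\le K\le N$ put $q_N(f)=P_Q(u_NP_N(1-S_{Q^5})f)$. Split $P_Nf$ at the space-time frequencies $Q^5$ and $16N$. By \eqref{b4}, \eqref{ell} and \eqref{prod}, if $0\le s<1$ and $\|f\|_{Z^{-s}}\le1$, then
\begin{gather}
\|\Delta_K\chi(W_NP_Nf-2u_Nq_N(f))\|_{Z_*}\la Q^{5s}+N^s/Q,\label{s1}\\
\|\chi(q_N(f)-P_Q(u_NP_Nf))\|_{L^2}\la Q^{5s}+Q^{1/2}.\label{s2}
\end{gather}
By \eqref{prod} we also have
\begin{equation}\label{s3}
\|\Delta_K(\chi u_Nq)\|_{Z_*}\la\|\chi q\|_{L^2}\qquad\text{whenever }q=\Pi_{2Q}q .
\end{equation}
The difference of the nonlinearities is
\begin{equation}\label{diff}
F_N(u)-F_N(u')=(V_N+b_N)v_N,\qquad V_N=\tfrac32(W_N+W_N')-\tfrac12v_N^2 .
\end{equation}

\begin{lem}\label{reg}
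Almost surely $\chi1_+v\in Z^{-s}$ for every $s>0$ and every cutoff $\chi$.
\end{lem}

\begin{proof}
Let $s\le1/2$ be the infimum of the exponents which work for all cutoffs, and suppose that $s>0$. We have $2u_Nv_N=W_N-W_N'+v_N^2$, and $\|W_M-W_M'\|_{L^\infty}\la M^{1/2}$ by \eqref{b1}. We use this bound at $M=\min(N,Q^{3/2})$, and \eqref{q1} for larger $M$. This gives $\|P_Q(u_Nv_N)\|_{L^2}\la Q^{3/4}$. Apply \eqref{b2} and \eqref{s1}--\eqref{diff} with $f=\tilde\chi1_+v$. We obtain
$$\|\Delta_K\chi1_+(F-F')\|_{Z_*}\la KN^{-1/2}+Q^{5s}+Q^{3/4}+N^s/Q .$$
Take $Q=K^\theta$ with $\theta=\min(s,1/6)$, and $N=K^{2-2s+a}$ with $a>0$ small. Since $s-2s^2<\theta$, all four exponents of $K$ are smaller than $s$. In view of \eqref{eq}, this contradicts the definition of $s$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{uniq}]
Let $0<\delta\le1/8$ be a constant chosen below, and let $s=(\delta/k)^2$. For a pair of functions set $\A_N=\A_N(f,h)=\chi(V_NP_Nf+b_Nh)$, and
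\begin{gather*}
{\mathcal D}_M(f,h)=\|[\A]_M\|_{H^{-k}}+\|\chi[uP]_Mf\|_{L^2H^{-k}}+\|\chi[u'P]_Mf\|_{L^2H^{-k}},\\
\|(f,h)\|_\gamma=\|f\|_{Z^{-s}}+\gamma^{1/2}\|f\|_{L^2}+\|h\|_{L^2}+\sup_MM^\delta{\mathcal D}_M(f,h).
\end{gather*}
If this norm is finite, then $g=\lim\A_N$ exists. We define the linear map
$${\mathbf T}(f,h)=(f^+,\chi f),\qquad f^+=-{\mathcal I}_\gamma g .$$
We shall show that ${\mathbf T}$ is a strict contraction for large $\gamma$. Assume that $\|(f,h)\|_\gamma\le1$. The constants below do not depend on $\gamma$.

{\bf First step: estimate for $g$.}
Fix $K$, and let $N_1=K^{1+\varepsilon}$ and $N_2=K^{k/\delta}$. By the definition of the norm, $\|\Delta_K(g-\A_{N_2})\|_{Z_*}\lesssim1$ and $\|\chi P_Q(u_NP_Nf)\|_{L^2}\lesssim Q^k$. The terms of $\A_N$ containing $v_N^2$ or $b_N$ are $\la1$ in $L^2$. Using \eqref{s1}--\eqref{s3} with $Q=K^{s/(k+1)}$, we get
$$\|\Delta_K\A_{N_1}\|_{Z_*}\la K^{sk/(k+1)+\varepsilon}.$$
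For $\A_{N_2}-\A_{N_1}$ we use \eqref{s1} with $Q=K^{\delta/k}$, so that $Q^{5s}+N_2^s/Q\lesssim K^{s/2}$. The terms $\Pi_K((u_{N_2}-u_{N_1})q_{N_1}(f))$ and $P_Q((u_{N_2}-u_{N_1})S_{Q^5}f)$ are negligible. Hence
$$\|\chi(q_{N_2}(f)-q_{N_1}(f))\|_{L^2}\lesssim1+Q^kN_1^{-\delta}\lesssim1,$$
and \eqref{s3} applies. Thus $\|g\|_{Z_*^{-s'}}\lesssim1$ for some $s'<s$. By \eqref{duh}, the first three terms of $\|{\mathbf T}(f,h)\|_\gamma$ are $O(\gamma^{-c})$ for some $c>0$.

{\bf Second step: the structure of $\A_N$.}
Fix a large $M$, and let $N=M^{50k/\delta}$. By \eqref{b4} and \eqref{ell}, $\|\A_N\|_{Z_*}\la N^s$. So $g-\A_N$ is $\la N^s$ in $Z_*^{-s}$, and it is $O(N^{-\delta})$ in $H^{-k}$. Splitting it at frequency $N^{\delta/2k}$, we find that $p=-{\mathcal I}_\gamma\A_N$ satisfies
$$\|f^+-p\|_{L^2}\lesssim M^{-5},\qquad\|p\|_Z\la N^s .$$
By \eqref{b1}, we may therefore replace $f^+$ by $p$ in ${\mathcal D}_M$.

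Let $Q$ be a small power of $M$, and let $f_0=S_{Q^5}f$. We claim that
\begin{equation}\label{struct}
\A_N=3\chi\XX_Nf_0+\chi X_Nq+r+e,
\end{equation}
where $\|q\|_{L^2H^k}+\|r\|_{L^2}\la Q^CN^s$ and $\|e\|_{Z_*}\la N^s/Q$. For $\chi W_Nf_0$ this follows from Lemma~\ref{approx} with parameter $Q^{30}$, since $\|f_0\|_{C^3}\lesssim Q^{25}$. For $f_1=(S_{16N}-S_{Q^5})P_Nf$, write
$$\chi W_Nf_1=2\chi(X_N+w_N)P_Q(u_Nf_1)+S_{Q^5}\chi{\mathcal N}f_1+(1-S_{Q^5})\chi{\mathcal N}f_1 .$$
By \eqref{b1}, \eqref{b4} and \eqref{prod}, the term with $X_N$ contributes to $q$, the last term to $e$, and the others to $r$. The same applies to $W_N'$. By \eqref{ell} and \eqref{b1}, all the remaining terms of $\A_N$ can be put in $r$.

{\bf Third step: estimate for ${\mathcal D}_M(p,\chi f)$.}
Consider the operators $\chi[\XX P]_M$ and $\chi[XP]_M$, with values in $H^{-k}$ and $L^2H^{-k}$ respectively. Their norms are $\la1$ on $Z$, and $\la M^{-1/4}$ on $Z^{1/2}$. For the first operator this follows by duality from $\|\chi\XX_M\|_{Z_*}\la1$ and \eqref{b3}. For the second it follows from \eqref{b1} and the usual product estimates. This takes care of ${\mathcal I}_\gamma e\in Z$ and ${\mathcal I}_\gamma r\in Z^{1/2}$.

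To the first two terms of \eqref{struct} we apply Lemma~\ref{loops}, noting that $\gamma^{1/2}\|f_0\|_{L^2}\le1$ and $\|f-f_0\|_{L^2}\lesssim Q^{-1}$. If $Q$ is a small enough power of $M$, we obtain
\begin{equation}\label{gauss}
\|3\chi[\XX P]_Mp+\chi^2[b]_Mf\|_{H^{-k}}+\|\chi[XP]_Mp\|_{L^2H^{-k}}\la N^sM^{-c_1},
\end{equation}
where $c_1>0$ is an absolute constant.

It remains to return from $X,\XX$ to $u,V$. Since $p\in L^2H^{1/2}$, the bound \eqref{b1} and Lemma~\ref{reg} give
$$\|\chi[wP]_Mp\|_{L^2H^{-k}}+\|\chi[v^2P]_Mp\|_{L^1}\la N^sM^{-1/2}.$$
Next apply Lemma~\ref{approx} at the levels $M$ and $2M$, with a new parameter $Q_1$. It gives
$$\chi[WP]_Mp=\chi[\XX P]_Mp+2\bar w\chi[XP]_Mp+\bar r[P]_Mp,$$
up to an error $\la N^s/Q_1$ in $H^{-k}$. By \eqref{gauss}, the last two terms are $\la Q_1^CN^s(M^{-c_1}+M^{-1/2})$. Taking for $Q_1$ a small power of $M$, we conclude that
$${\mathcal D}_M(f^+,\chi f)\la N^sM^{-c_2}=M^{5\delta/2-c_2},$$
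where $c_2>0$ does not depend on $\delta$.

{\bf Fourth step: conclusion.}
Choose $\delta=\min(1/8,c_2/5)$, so that ${\mathcal D}_M(f^+,\chi f)\lesssim M^{-2\delta}$ for large $M$. On the other hand, \eqref{b1} and the $L^2$ bounds on $f^+$ and $f$ give ${\mathcal D}_M(f^+,\chi f)\lesssim M^2\gamma^{-1/2}$ for all $M$. Together with the first step, this shows that $\|{\mathbf T}\|\lesssim\gamma^{-c}$. We fix a (random) $\gamma$ for which $\|{\mathbf T}\|\le1/2$.

Start from $f=h=e^{-\gamma t}\tilde\chi1_+v$. This pair has finite norm, by Lemma~\ref{reg}, \eqref{diff}, the rate of convergence of $F_N$, the identity $2u_Nv_N=W_N-W_N'+v_N^2$, and \eqref{q1}. Suppose that both components of a pair equal $e^{-\gamma t}1_+v$ for $t<T/2$, and choose $\chi=1$ on $[0,T/2]$. Then $g=e^{-\gamma t}1_+(F-F')$ for $t<T/2$. By \eqref{eq} and the causality of ${\mathcal I}_\gamma$, the image of the pair under ${\mathbf T}$ has the same property. Since ${\mathbf T}^n(f,h)\to0$, it follows that $v=0$ on $[0,T/2]$.
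\end{proof}

\section{Proof of Theorem~\ref{main}}
\begin{lem}\label{exist}
Let $\bu^j$ solve \eqref{trunc} with initial law $\mu_{L_j}$. The laws of $\bu^j$ are tight in $C(\R;H^{-5}\times H^{-5})$, and every limit is a Gibbs solution at level $\infty$.
\end{lem}

\begin{proof}
The process $\bu^j$ is a Gibbs solution at level $L_j$, because $e_N=0$ for $N\ge2L_j$. By Corollary~\ref{uniform} and \eqref{force}, uniformly in $j$,
$$\big\|\,\|\pi^j(t)-\pi^j(s)\|_{H^{-4}}\big\|_p\lesssim|t-s|N^{1/4}+N^{-1/4},\qquad|t-s|\le1 .$$
Take $N\sim|t-s|^{-2}$. Since $\partial_tu^j=\pi^j$, Kolmogorov's criterion gives tightness. Any limit has marginals $\mu$ and satisfies $\partial_tu=\pi$. For fixed $N$, the map $F_N$ is continuous from $H^{-5}$ to $C^\infty$, and it does not depend on $j$ for large $j$. So the bound of Corollary~\ref{uniform} passes to the limit by Fatou's lemma.
\end{proof}

We can now finish the proof. The class of Gibbs solutions is stable under time translation, and under the reversal $(u,\pi)(t)\mapsto(u,-\pi)(-t)$. Iterating Proposition~\ref{uniq}, two Gibbs solutions with the same initial value almost surely coincide on $\R$.

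Next we use the Yamada-Watanabe argument. Take a solution given by Lemma~\ref{exist}, and form two copies of it which share the initial value $\bu_0$ and are conditionally independent given $\bu_0$. They coincide almost surely. Hence the conditional law of the path given $\bu_0$ is a Dirac mass, and this defines $(\Phi_t\bu_0)_{t\in\R}$. Pathwise uniqueness now gives (2). Applying (2) to $t\mapsto\Phi_{t+s}\bu_0$ gives the group property, which completes (1). Finally, by (2) all the limits in Lemma~\ref{exist} have the same law, which proves (3).\qed

\end{document}
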